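\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Ex}[Theorem]{Example}

\def\C{\mathbb{C}}\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}\def\sF{\mathscr{F}}\def\sL{\mathscr{L}}\def\sK{\mathscr{K}}
\def\cD{\mathcal{D}}\def\cV{\mathcal{V}}\def\e{\varepsilon}
\DeclareMathOperator{\sing}{Sing}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\At}{At}\DeclareMathOperator{\ev}{ev}

\title[Rational curves tangent to distributions]{Rational curves tangent to non-integrable\\ holomorphic distributions}
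\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an algebraic Chow--Rashevskii theorem, which extends the rational connectedness of the leaves of positive foliations to non-integrable distributions. For a bracket generating distribution with positive tangent sheaf, we identify a linear obstruction to the existence of tangent rational curves. When it vanishes, we show that any finite set of points, and even of tangent jets, lies on a single rational curve tangent to the distribution. In particular, this holds on the regular locus of every codimension one distribution of degree at most $n-2$ on $\P^n$, $n\ge3$, with isolated singularities. The curves are obtained by adding rapid oscillations to the Frobenius pull-back of a curve which need not be tangent, and lifting the result to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

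The positivity of the tangent sheaf of a foliation governs the geometry of its leaves. By work of Miyaoka \cite{Mi}, Bogomolov and McQuillan \cite{BM,KST}, and Campana and P\u{a}un \cite{CP}, if all its torsion free quotients have positive degree, then the leaves are algebraic and the general leaf is rationally connected. Calvo-Andrade, Corr\^ea and Jardim \cite{CCJ} studied the tangent sheaves of arbitrary codimension one distributions on $\P^3$, and proved that they are stable when the singularities are isolated. Such distributions are never integrable, so they have no leaves. What does positivity say about them?

Call a curve \emph{horizontal} if it is tangent to the distribution. If the distribution is \emph{bracket generating}, that is, if its sections and their iterated brackets span every tangent space, then the Chow--Rashevskii theorem joins any two points by a horizontal path. We prove that, for positive distributions, these paths can be replaced by rational curves, up to an obstruction which we determine.

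We say that a distribution $\sF$ has the \emph{interpolation property} on an open subset $X$ of its regular locus if, for any finite set of horizontal jets $j_i:\Spec\C[\tau]/(\tau^{\ell+1})\to X$, there are a horizontal morphism $g:\P^1\to X$ and distinct points $t_i\in\C$ with $g(t_i+\tau)\equiv j_i(\tau)$. For $\ell=0$, this says that every finite subset of $X$ lies on an irreducible horizontal rational curve.

\begin{Main}\label{A}
Let $\sF$ be a codimension one distribution of degree $d$ on $\P^n$, $n\ge3$, with
$$\codim\sing(\sF)\ge\max\{3,d+2\}.$$
Then $\sF$ has the interpolation property on $\P^n\setminus\sing(\sF)$. In particular, this holds whenever $d\le n-2$ and $\sing(\sF)$ is finite.
\end{Main}

If $\sF$ is given by the form $\sum A_i\,dz_i$, with $\deg A_i=d+1$, the theorem provides polynomial solutions $z(t)$ of the differential equation $\sum A_i(z)z_i'=0$ through arbitrary regular points. No genericity is assumed. The range $d\le n-2$ is exactly the one where $\det T_\sF$ is ample.

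Theorem \ref{A} is deduced from a general criterion. Let $X$ be a smooth quasi-projective variety, and let $\beta\in H_2(X,\Q)$. A \emph{$\beta$-curve} is a morphism $\P^1\to X$ whose class is a positive multiple of $\beta$. We assume:
\begin{equation}\tag{$*$}\label{star}
\text{$X$ is simply connected, and each of its points lies on a very free $\beta$-curve.}
\end{equation}
For instance, $X$ may be the complement of any closed subset of codimension at least two in a Fano manifold (Lemma \ref{fano}). A torsion free sheaf on $X$ is \emph{positive} if all its nonzero torsion free quotients have positive degree on $\beta$. Every $\mu$-semistable sheaf of positive degree is positive.

Positivity alone is not enough. If a line bundle has a partial connection along $\sF$, then it has degree zero on every compact horizontal curve, and this can exclude all such curves from the regular locus (Example \ref{example}). Definition \ref{obs} extends this condition to principal bundles, and defines a linear subspace of \emph{unobstructed} classes in $H_2(X,\Q)$. Our main result says that there is no other obstruction.

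\begin{Main}\label{B}
Assume \eqref{star}, and let $T_\sF\subset TX$ be a positive, bracket generating subbundle, of any rank. The following are equivalent:
\begin{enumerate}
\item[(i)] there is a horizontal $\beta$-curve;
\item[(ii)] $\beta$ is unobstructed;
\item[(iii)] $\sF$ has the interpolation property on $X$, with $\beta$-curves.
\end{enumerate}
\end{Main}

The obstruction often vanishes for cohomological reasons.

\begin{Main}\label{C}
Let $Y$ be a Fano manifold of dimension $n\ge3$, with an ample divisor $H$. A codimension one distribution $\sF$ on $Y$ has the interpolation property on $Y\setminus\sing(\sF)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $T_\sF$ is positive for $H^{n-1}$, $\det N_\sF$ is ample, and $\codim\sing(\sF)\ge3$;
\item[(ii)] $Y$ has Picard number one, $\det T_\sF$ is ample, and $\sing(\sF)$ is finite.
\end{enumerate}
In addition, a general Pfaff system $\omega_i\in H^0(\Omega^1_{\P^n}(a_i))$, $1\le i\le q$, with $a_i\ge2$, $\sum a_i\le n$ and $n-q\ge5$, has the interpolation property outside a closed subset of codimension at least four.
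\end{Main}

For $T_\sF=TX$, interpolation is the theory of Koll\'ar, Miyaoka and Mori \cite{KMM}, \cite[IV.3]{K1}. For the contact structure on $\P^3$, Bryant \cite{Br} gave an explicit formula for the horizontal curves, from which Alarc\'on, Forstneri\v{c} and L\'arusson \cite{AFL} derived interpolation theorems. Minimal rational curves are sometimes horizontal for degree reasons, a fact used in the study of Fano distributions \cite{ACM}. Dense transcendental horizontal curves are constructed in \cite{FR}.

Our method needs neither explicit solutions nor curves of low degree. It can be seen on the contact form $z_0dz_1-z_1dz_0+z_2dz_3-z_3dz_2$. The line $(1:s:0:0)$ is not horizontal, but
$$t\longmapsto(1:t^p:\e t:\e t^{p-1})$$
is horizontal when $p+(p-2)\e^2=0$. This is a $p$-adically small perturbation of a $p$-fold cover of the line. In general, $f(t^p)$ is horizontal in characteristic $p$, since its derivative vanishes, but it is usually a very singular point of the scheme of horizontal curves. We deform it to a smooth point, and smooth points lift to characteristic zero.

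Several ingredients are borrowed. The use of Frobenius to gain deformations goes back to Mori \cite{Mo}. Producing Lie brackets by oscillations with independent frequencies is a technique from control theory, see \cite{Liu}. We organize the brackets with Kapranov's free Lie algebroid \cite{Ka}, and remove redundant equations in the spirit of Bloch's semiregularity \cite{Bl}.

Section \ref{sec:obs} defines the obstruction. Sections \ref{sec:pos} and \ref{sec:alg} produce a suitable curve $f$, Section \ref{sec:osc} constructs the oscillations, and Section \ref{sec:lift} proves Theorem \ref{B}. Theorems \ref{A} and \ref{C} are proved in Section \ref{sec:app}.

\section{Distributions and the obstruction}\label{sec:obs}

\subsection{Notation}
Varieties are complex, unless stated otherwise. A \emph{distribution} on a smooth variety $X$ is an exact sequence
$$\sF:\ 0\longrightarrow T_\sF\longrightarrow TX\stackrel{\omega}{\longrightarrow}N_\sF\longrightarrow0$$
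with $N_\sF$ torsion free. Its singular set is the locus where $N_\sF$ is not locally free.

Until the end of Section \ref{sec:lift}, we keep the hypotheses of Theorem \ref{B}. We write $D=T_\sF$ and $N=N_\sF$, and we let $q$ be the rank of $N$. We also write $\Omega=\Omega^1_{\P^1}$. Thus $g:\P^1\to X$ is horizontal if $\omega(dg)\in H^0(\Omega\otimes g^*N)$ vanishes. A jet $j$ of order $\ell$ is horizontal if $\omega(dj/d\tau)\equiv0 \bmod\tau^\ell$.

Recall that $f:\P^1\to X$ is \emph{free}, or \emph{very free}, if $f^*TX$ is nef, or ample. We use the following facts from \cite[II.3 and II.7]{K1}. A general deformation of a free curve avoids any given closed subset of codimension at least two. A very free curve can be deformed so as to pass through a general point and avoid such a subset, while keeping fixed one point outside that subset. Finally, a map $f$ from a tree of rational curves, with a set $\Sigma$ of smooth marked points, can be smoothed keeping the images of the markings fixed if $H^1(f^*TX(-\Sigma))=0$.

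\subsection{The obstruction}
Let $\pi:P\to X$ be a principal bundle under a connected linear algebraic group $G$, with Atiyah bundle $\At(P)=TP/G$. A \emph{partial connection} on $P$ is a lift $D\to\At(P)$ of the inclusion $D\subset TX$. It defines a subbundle $D_P\subset TP$. Consider the subcomplex
$$I_P^\bullet=\big(0\to D_P^\perp\to\Omega^2_P\to\Omega^3_P\to\cdots\big)$$
of the algebraic de Rham complex, where $D_P^\perp\subset\Omega_P^1$ is the annihilator of $D_P$. Let $B(P)$ be the image of $\mathbb H^2(P,I_P^\bullet)$ in $H^2(P,\C)$.

Since $X$ is simply connected, $H_2(X,\Q)=\pi_2(X)\otimes\Q$. Since $\pi_2(G)=0$, the map $\pi_2(P)\to\pi_2(X)$ is injective.

\begin{Def}\label{obs}
A class in $H_2(X,\Q)$ is \emph{unobstructed} if, for every such $P$ with a partial connection, it lifts to $\pi_2(P)\otimes\Q$, and its lift is annihilated by $B(P)$.
\end{Def}

\begin{Lemma}\label{necessary}
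The class of a horizontal morphism $g:\P^1\to X$ is unobstructed.
\end{Lemma}
\begin{proof}
The partial connection induces a connection on $g^*P$, which is flat and has no monodromy. So $g$ lifts to a curve $\tilde g:\P^1\to P$ tangent to $D_P$. Every form in $I_P^\bullet$ pulls back to zero under $\tilde g$.
\end{proof}

The implication (iii)$\Rightarrow$(i) of Theorem \ref{B} is trivial, so it remains to prove (ii)$\Rightarrow$(iii).

\section{Positive sheaves on rational curves}\label{sec:pos}

For a coherent sheaf $E$, set $\deg E=c_1(E)\cdot\beta$. These degrees lie in a discrete subgroup of $\Q$. Every prime divisor has positive degree, because by \eqref{star} it meets a $\beta$-curve which it does not contain. A torsion free sheaf which is locally free and ample along a free $\beta$-curve is positive.

\begin{Lemma}\label{plus}
A vector bundle $E$ on $X$ has a saturated positive subsheaf $E^+$, possibly zero, such that every subsheaf of $E/E^+$ has degree $\le0$. Every morphism from a positive sheaf to $E/E^+$ vanishes.
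\end{Lemma}
\begin{proof}
Restricting to a general member of a fixed family of free $\beta$-curves, we see that the degrees of subsheaves of $E$ are bounded above. Among the saturated subsheaves of largest degree, take one of smallest rank.
\end{proof}

The next lemma is of Grauert--M\"ulich type, cf. \cite{LRT}.

\begin{Lemma}\label{restriction}
Let $E$ be a positive sheaf, locally free at the points $x_1,\dots,x_k$. There is a very free $\beta$-curve $f$ through these points, contained in the locus where $E$ is locally free, with $f^*E$ ample.
\end{Lemma}
\begin{proof}
Removing a subset of codimension two, we may assume that $E$ is locally free, of rank $r$. We may also assume that $TX$ is a direct summand of $E$.

First, there is a component $M$ of the scheme of very free $\beta$-curves such that the evaluation $\ev_0:M\to X$ has irreducible general fibre. To see this we use a device from \cite{K2}. Let $F=\C(X)$, and let $x\in X(F)$ be the generic point. Take a very free $\beta$-curve over $\overline F$ sending $0$ to $x$. Attach its Galois conjugates, at conjugate points, to a line $\P^1_F$ mapped constantly to $x$, and mark one more $F$-point on this line. We obtain a smooth $F$-point of the stack of pointed genus zero maps sending the marking to $x$. The component containing it is therefore geometrically irreducible, and its general member is a very free $\beta$-curve. This gives $M$.

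The component $M_m$ containing the covers $f(s^m)$, $f\in M$, has the same property. Indeed, the general fibre of $\ev_0$ on $M_m$ is smooth, monodromy permutes its components transitively, and the covers single out one of them.

Let $f\in M_m$ be general, with $f^*E=\bigoplus\O(e_i)$ and $e_1\ge\dots\ge e_r$. Suppose that $e_i-e_{i+1}\ge2$. The first $i$ summands form a subbundle $E'\subset\ev^*E$ over a neighborhood of $\P^1\times\{f\}$. Along this curve, the relative tangent bundle of $\P^1\times M_m\to\P^1\times X$ is
$$\ker\big(H^0(f^*TX)\otimes\O\to f^*TX\big),$$
which is a sum of copies of $\O(-1)$. It has no nonzero morphism to $E'^\vee\otimes(\ev^*E/E')$. Hence $E'$ is constant along the fibres, and generically descends to $\P^1\times X$. By invariance under reparametrization, it comes from a saturated subsheaf of $E$.

Using the last such gap, or the zero subsheaf if there is none, we obtain a torsion free quotient $E''$ of $E$ such that $f^*E''$ has smallest degree $e_r$ and consecutive degrees differing by at most one. The degree of $f^*E''$ is a positive multiple of $m$, so $e_r\ge m/r-r$. Thus $f^*E$ is ample for $m>r^2$.

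Now take very free $\beta$-curves joining each $x_i$ to one general point, glue them there to a constant line, and smooth the resulting tree. This gives a $\beta$-curve $h$ through all the $x_i$, with $H^1(h^*TX(-\Sigma))=0$ for the set $\Sigma$ of markings. At general points of $h$, attach $b$ $\beta$-curves on which $E$ is ample, and smooth again, fixing the $x_i$. Let $L$ be the line bundle on the comb of degree $-1$ on each tooth and $b-2$ on the handle. For large $b$ we have $H^1(E\otimes L)=0$. By semicontinuity $H^1(E(-2))=0$ on the smoothing, which means that $E$ is ample there.
\end{proof}

Applying the lemma to direct sums, we see that tensor products of positive sheaves are positive, modulo torsion.

\section{The Lie algebroid generated by the distribution}\label{sec:alg}

\subsection{A quotient of finite rank}
A \emph{Lie algebroid} is a quasi-coherent sheaf $A$ with a Lie bracket and an $\O_X$-linear, bracket preserving \emph{anchor} $A\to TX$, $u\mapsto\bar u$, such that $[u,av]=a[u,v]+\bar u(a)v$ for functions $a$.

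By \cite[2.1.2, 2.2.5(a), 2.2.6]{Ka}, there is a free Lie algebroid $\sL$ generated by $D$. Every lift of $D$ to a Lie algebroid extends uniquely to $\sL$. It has an exhaustive filtration $D=\sL_1\subset\sL_2\subset\cdots$, compatible with brackets, whose associated graded is the free $\O_X$-Lie algebra $\bigoplus\Lie_j(D)$.

The bracket map $D^{\otimes j}\to\Lie_j(D)$ is a split surjection. Hence every $\sL_j$ is ample on any rational curve on which $D$ is ample. As $D$ is bracket generating, $\sL_j\to TX$ is surjective for large $j$. Consequently, a coherent sheaf with a partial connection along $D$ is locally free: it is an $\sL$-module, so it locally has a connection.

\begin{Prop}\label{quotient}
There are an integer $j$ and a quotient Lie algebroid $A$ of $\sL$, with exact sequences of vector bundles
$$0\to E\to\sL_j\to A\to0,\qquad 0\to Q\to A\to TX\to0,$$
in which $E$ is positive.
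\end{Prop}
\begin{proof}
For large $j$, let $\sK_j$ be the kernel of $\sL_j\to TX$, and put $Q_j=\sK_j/\sK_j^+$. By Lemma \ref{plus}, $\sK_j^+\subset\sK_{j+1}^+$, so there are maps $Q_j\to Q_{j+1}$.

The kernel of such a map has degree $\le0$. Its cokernel $C_j$ is a quotient of the positive bundle $\Lie_{j+1}(D)$. So $\deg C_j\ge0$, with equality only if $C_j$ is supported in codimension at least two. Since
$$\deg Q_j+\deg C_j\le\deg Q_{j+1}\le0,$$
we have $\deg C_j=0$ for all large $j$. The ranks of the $Q_j$ are then non-increasing, so they stabilize. From that point on, the $Q_j$ form an increasing chain inside one reflexive hull. Hence they are eventually equal to a coherent sheaf $Q$.

The bracket induces an $\O_X$-linear map $D\otimes\sK_j^+\to Q_{j+1}$, which vanishes by positivity. Since $D$ generates $\sL$, the union $\sK^+$ of the $\sK_j^+$ is an ideal. Put $A=\sL/\sK^+$. The kernel of its anchor is $Q$, which is an $\sL$-module and hence locally free. Take $E=\sK_j^+$ with $j$ large.
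\end{proof}

We fix these objects, and let $c$ be the rank of $Q$. Note the exact sequence
\begin{equation}\label{seq}
0\to Q\to A/D\to N\to0.
\end{equation}

\subsection{The holonomy bundle}

\begin{Prop}\label{torsor}
The bundle $Q$ is associated with a principal bundle $P$, under a connected linear algebraic group $G$, such that $\At(P)$ is a quotient of $A$. If $\beta$ is unobstructed, and $g$ is a $\beta$-curve with $g^*P$ trivial, then $dg$ lifts to a section of $\Omega\otimes g^*A$.
\end{Prop}
\begin{proof}
The algebroid $A$ acts on $Q$ by the bracket. The kernel of this action is the centre $\mathfrak z$ of $Q$, which is a subbundle. So $A/\mathfrak z$ defines a regular, $GL_c$-invariant foliation on the frame bundle of $Q$, and every leaf maps onto $X$.

The action extends to the projective completion of the vector bundle $\Hom(\C^c,Q)$. A curve on which $D$ is ample lifts to a free curve in this completion. A general deformation of the lift avoids the singularities of the extended foliation. Along it, the tangent bundle of the foliation is generically a quotient of the pull-back of $A$, so it is ample. By \cite[Theorem 1]{KST}, applied on a smooth compactification, the leaves meeting such a curve are algebraic.

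Let $P$ be an algebraic leaf in the frame bundle. It is closed, because the foliation is regular there. It is a principal bundle under its stabilizer $G$, and $G$ is connected because $X$ is simply connected. By construction $\At(P)=A/\mathfrak z$, so $D\subset A$ gives a partial connection on $P$.

The action of $A$ on $P$ makes $\pi^*A$ a Lie algebroid on $P$, for which the tautological frame of $\pi^*Q$ is parallel. In this frame $\pi^*\mathfrak z$ is a constant subspace $\mathfrak z_0\subset\C^c$. We get an extension
$$0\to\mathfrak z_0\otimes\O_P\to\pi^*A\to TP\to0,$$
with $\mathfrak z_0$ central, which is split over $D_P$. Extend this splitting to local splittings $\sigma_i$ over $TP$. The differences $\sigma_i-\sigma_j$ lie in $D_P^\perp\otimes\mathfrak z_0$. Together with the curvatures of the $\sigma_i$, which are closed $2$-forms, they form a $2$-cocycle of $I_P^\bullet\otimes\mathfrak z_0$.

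If $g^*P$ is trivial, lift $g$ to $\tilde g:\P^1\to P$. The value of our cocycle on $\tilde g$ is the class of $\tilde g^*(\sigma_i-\sigma_j)$ in $H^1(\Omega)\otimes\mathfrak z_0$. This class is the obstruction to lifting $d\tilde g$ to $\tilde g^*\pi^*A=g^*A$, and it vanishes if $\beta$ is unobstructed.
\end{proof}

From now on, assume that $\beta$ is unobstructed. Fix $k\ge1$ horizontal jets $j_\zeta$ of order $\ell$, based at points $x_\zeta$. We index them by the set $\Sigma\subset\P^1$ of $k$-th roots of unity.

\begin{Cor}\label{goodcurve}
There is a $\beta$-curve $f$ with $f(\zeta)=x_\zeta$ for all $\zeta\in\Sigma$, such that $f^*D(-\Sigma)$ and $f^*E$ are ample and $f^*P$ is trivial.
\end{Cor}
\begin{proof}
Apply Lemma \ref{restriction} to $D\oplus E$. Since $\beta$ lifts to $\pi_2(P)\otimes\Q$, the topological class in $\pi_1(G)$ of the pull-back of $P$ is torsion. Compose the curve with a self-map of $\P^1$, of large and divisible degree, taking suitable values on $\Sigma$. All the conditions then hold, except that $f^*P$ is only known to be topologically trivial.

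Let $\bar P$ be the quotient of $P$ by the unipotent radical of $G$. The bundle $f^*\At(\bar P)(-\Sigma)$ is a quotient of $f^*\sL_j(-\Sigma)$, so it is ample. Hence the Kodaira--Spencer map $H^0(f^*TX(-\Sigma))\to H^1(f^*\ad\bar P)$ is surjective. On $\P^1$, a topologically trivial bundle with connected reductive group deforms to the trivial bundle \cite{Ra}. So $\bar P$ is trivial on a general deformation of $f$ with fixed values on $\Sigma$. On that curve $P$ reduces to a unipotent group, and it is trivial because $H^1(\O_{\P^1})=0$.
\end{proof}

\section{Oscillating deformations}\label{sec:osc}

Fix $f$ as in Corollary \ref{goodcurve}, and let $s$ be the coordinate on its source. Put
$$W=H^0(f^*N(-0-\infty)),\qquad h=\dim W=\deg f^*N-q.$$

\subsection{Brackets on the space of curves}
Let $M$ be a small affine neighborhood of $f$ in $\Hom(\P^1,X)$. It is smooth, and the spaces $H^0(g^*D)$ form a subbundle $\cD\subset TM$, with quotient $H^0(g^*N)$.

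Consider sections of $\cD$ which project, under both $\ev_0$ and $\ev_\infty$, to local vector fields on $X$. We say that such a section has \emph{type $+$} if its projection under $\ev_\infty$ is zero, and \emph{type $-$} if its projection under $\ev_0$ is zero. The map $\cD\to\ev_0^*D\oplus\ev_\infty^*D$ is surjective. Hence every element of $H^0(f^*D(-\infty))$ is the value at $f$ of a field of type $+$, and every element of $H^0(f^*D(-0))$ is the value of a field of type $-$.

A \emph{mixed bracket} of length $m\ge1$ is a field
$$[Y_1,[Y_2,\dots,[Y_m,Y_0]\dots]],$$
where $Y_0$ has type $-$, $Y_m$ has type $+$, and each of the other fields has one of the two types. Any iterated bracket involving both types projects to zero under $\ev_0$ and $\ev_\infty$. So its value at $f$ defines an element of $W$.

\begin{Lemma}\label{brackets}
There are $h-c$ mixed brackets with linearly independent values in $W$.
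\end{Lemma}
\begin{proof}
A section $u$ of $\ev^*\sL$ on $\P^1\times M$ maps to a section of $\ev^*TX$, that is, to a vector field $\bar u$ on $M$. Write locally $u=\sum a_iu_i$ and $v=\sum b_lv_l$, with $u_i,v_l$ sections of $\sL$. The usual bracket of the inverse image algebroid is
$$[u,v]=\sum a_ib_l[u_i,v_l]+\sum\bar u(b_l)v_l-\sum\bar v(a_i)u_i.$$
It lifts the bracket of vector fields on $M$. The last two sums have lower filtration, so it induces the pointwise bracket on the graded pieces. If $u$ and $v$ restrict on $\{0\}\times M$ to pull-backs of sections of $\sL$, then $[u,v]$ restricts to the pull-back of their bracket. The same holds at $\infty$.

Thus the value at $f$ of a mixed bracket of length $m$ lifts to $H^0(f^*\sL_{m+1}(-0-\infty))$, and the symbol of the lift is the pointwise bracket. These symbols span $H^0(f^*\Lie_{m+1}(D)(-0-\infty))$. Indeed, $H^0(f^*D)$ is spanned by values of fields of the two types, the multiplication map
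$$H^0(f^*D)^{\otimes(m-1)}\otimes H^0(f^*D(-\infty))\otimes H^0(f^*D(-0))\to H^0(f^*D^{\otimes(m+1)}(-0-\infty))$$
is surjective, and $\Lie_{m+1}(D)$ is a direct summand of $D^{\otimes(m+1)}$.

By induction on the filtration, the lifts span $H^0(f^*\sL_j(-0-\infty))$ modulo $H^0(f^*D(-0-\infty))$. Since $f^*E$ and $f^*D$ are ample, their images span $H^0(f^*(A/D)(-0-\infty))$. By \eqref{seq}, the image of this space in $W$ has codimension $h^1(f^*Q(-2))=c$.
\end{proof}

\subsection{Horizontal loops}
We now introduce a second variable $t$, and set
$$\theta=t\frac{\partial}{\partial t},\qquad\rho(t)=(1-t^k)^\ell.$$
Let $m_1,\dots,m_{h-c}$ be the lengths of the brackets in Lemma \ref{brackets}, and let $m$ be the largest of them. If $h=c$, take $m=0$.

\begin{Prop}\label{loops}
There are linearly independent $n_1,\dots,n_{h-c}\in W$, and morphisms
$$\Gamma_\nu(s,t):\P^1\times\mathbb G_m\times\Spec\C[\e,\eta]/(\e^{2m+1},\eta^2)\longrightarrow X,\qquad1\le\nu\le h-c,$$
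with the following properties:
\begin{enumerate}
\item[(i)] the $\Gamma_\nu$ agree modulo $\eta$, and are equal to $f(s)$ modulo $(\e,\eta)$;
\item[(ii)] $\Gamma_\nu\equiv f(s)$ modulo $(1-t^k)^{\ell+1}$;
\item[(iii)] $\omega(\theta\Gamma_\nu)\equiv\eta\,\e^{m_\nu}\rho(t)\,n_\nu(s)$ modulo $\eta\e^{m_\nu+1}$;
\item[(iv)] $\Gamma_\nu(0,t)$ extends over $t=0$, and $\Gamma_\nu(\infty,t)$ extends over $t=\infty$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write the $\nu$-th bracket as $[Y_{\nu,1},\dots,[Y_{\nu,m_\nu},Y_{\nu,0}]\dots]$. List the fields $Y_{\nu,i}$ with $i\ge1$ in lexicographic order, with repetitions, as $Y_1,\dots,Y_r$. For a large integer $\lambda$, set
$$a_i=\pm k\lambda^i,\qquad\varphi_i=t^{a_i}\rho(t),$$
where the sign is the type of $Y_i$. For a multi-index $\mu\in\mathbb N^r$ with $|\mu|\le2m$, let $J_\mu$ be the interval $[\mu\cdot a,\ \mu\cdot a+|\mu|k\ell]$. When $\lambda$ is large, these intervals are at mutual distance greater than $k\ell$. Note that $J_0=\{0\}$.

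\smallskip\noindent\emph{The flow.}
For words $w$ in $1,\dots,r$ of length at most $2m$, define Laurent polynomials $I_w$ in $t^k$ as follows: $I_\emptyset=1$, and $I_{wi}$ is the solution without constant term of
$$\theta I_{wi}=I_w\varphi_i.$$
By induction, the exponents of $I_w$ lie in $J_\mu$, where $\mu$ counts the letters of $w$. In particular the right hand side has no constant term, so the definition makes sense.

For $|w|+|w'|\le2m$, the product $I_wI_{w'}$ is the sum of the $I_{w''}$ over all shuffles $w''$ of $w$ and $w'$. Indeed, by induction the two sides have the same derivative, and they have the same constant term. Put $R=\C[t^{\pm k},\e]/(\e^{2m+1})$. The shuffle identities say that
$$S=\sum_w\e^{|w|}I_w\,Y_{w_1}\cdots Y_{w_{|w|}}$$
is an $R$-algebra automorphism of $\O(M)\otimes R$. Write $S=\Phi(t)^*$. Then $\Phi(t)$ satisfies
\begin{equation}\label{ode}
\theta\Phi=\e\sum\varphi_i\,Y_i\circ\Phi.
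\end{equation}
For every vector field $Y$ on $M$, we have
\begin{equation}\label{adjoint}
\Phi(t)^*Y=SYS^{-1}=\sum_w\e^{|w|}I_w\,\ad Y_{w_1}\cdots\ad Y_{w_{|w|}}(Y).
\end{equation}
Indeed, both sides, as functions $T(Y)$, satisfy $\theta T(Y)=\e\sum\varphi_iT([Y_i,Y])$ and have constant term $Y$.

The automorphism $\Psi(t)=\Phi(t)\circ\Phi(1)^{-1}$ also solves \eqref{ode}. Since $\rho$ divides every $\varphi_i$, it is the identity modulo $(1-t^k)^{\ell+1}$.

\smallskip\noindent\emph{The variations.}
Fix $\nu$. Let $w^\nu$ be the word formed by the indices of $Y_{\nu,1},\dots,Y_{\nu,m_\nu}$, and let $b$ be the sum of the corresponding $a_i$. The last letter has type $+$ and the largest frequency, so $b>k\ell$. Put
$$\Xi(t)=(\Psi(t)^*Y_{\nu,0})(f)\in T_fM\otimes R,$$
and let $\xi$ be the coefficient of $t^b$ in $\Xi$. By \eqref{adjoint}, no exponent of $\Xi$ lies in $[b-k\ell,b)$. Only the permutations $w$ of $w^\nu$ contribute to $\xi$, and the coefficient of $t^b$ in such an $I_w$ is
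$$c_w=\frac1{a_{w_1}(a_{w_1}+a_{w_2})\cdots(a_{w_1}+\dots+a_{w_{m_\nu}})}.$$
Since $\Phi(1)$ is the identity modulo $\e$, we get
$$\xi\equiv\e^{m_\nu}Z_\nu \bmod\e^{m_\nu+1},\qquad Z_\nu=\sum_wc_w\,\big(\ad Y_{w_1}\cdots\ad Y_{w_{m_\nu}}(Y_{\nu,0})\big)(f).$$
Let $n_\nu$ be the image of $Z_\nu$ in $W$. The word $w^\nu$ is increasing, so $c_w/c_{w^\nu}\to0$ as $\lambda\to\infty$ for every $w\ne w^\nu$. Therefore $n_\nu/c_{w^\nu}$ tends to the value of the $\nu$-th mixed bracket. We fix $\lambda$ so large that the $n_\nu$ are linearly independent.

The Laurent polynomial $\rho(t)(\xi-t^{-b}\Xi)$ has no constant term. Hence there is $V\in T_fM\otimes R$ with
$$\theta V=\rho(t)\,(\xi-t^{-b}\Xi),\qquad V(1)=0.$$
It is divisible by $(1-t^k)^{\ell+1}$. Define
$$\gamma_\nu(t)=\Psi(t)(f+\eta V(t)),\qquad\Gamma_\nu(s,t)=\ev(s,\gamma_\nu(t)).$$
Properties (i) and (ii) are clear. By \eqref{ode}, and because $d\Psi(\Xi)$ is a value of $Y_{\nu,0}$, we have
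$$\theta\gamma_\nu\equiv\eta\,d\Psi(\theta V)\equiv\eta\,\rho\,d\Psi(\xi)\pmod{\cD}.$$
This gives (iii).

\smallskip\noindent\emph{The two ends.}
Under $\ev_0$, the fields with $a_i<0$ project to zero. So $\Psi(t)$ covers an automorphism of a neighborhood of $f(0)$ which is polynomial in $t$. The field $Y_{\nu,0}$ also projects to zero, so $d\ev_0$ kills $\Xi$, $\xi$ and $V$. Hence $\Gamma_\nu(0,t)$ is regular at $t=0$.

Under $\ev_\infty$, the fields with $a_i>0$ project to zero, and the remaining $\varphi_i$ involve only negative powers of $t$. So both the automorphism covered by $\Psi(t)$ and the vector $d\ev_\infty(\Xi)$ are polynomial in $t^{-1}$. As $b>k\ell$, it follows that $d\ev_\infty(\xi)=0$ and that $d\ev_\infty(V)$ is polynomial in $t^{-1}$. This proves (iv).
\end{proof}

\section{Lifting from positive characteristic}\label{sec:lift}

\begin{proof}[Proof of Theorem \ref{B}]
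Choose a finitely generated subring $\Lambda\subset\C$, smooth over $\Z$ and containing $\Sigma$ and $1/k$, over which $X$, $D$, the sequence \eqref{seq}, the jets, $f$, the $n_\nu$ and the $\Gamma_\nu$ are defined. After localizing $\Lambda$, we may assume that $X$ is smooth over $\Lambda$, that the pull-backs by $f$ of our bundles have constant splitting type, and that Proposition \ref{loops} holds in every fibre.

All these data are now fixed. Choose a homomorphism from $\Lambda$ to an algebraically closed field $\Bbbk$ of large characteristic $p\equiv1\bmod k$. Let $g_0(t)=f(t^p)$, a curve over $\Bbbk$.

\smallskip\noindent\emph{Step 1: the equations.}
Consider the open subscheme of $\Hom_\Lambda(\P^1,X)$ where $g^*TX$ is ample and $g^*Q$ is trivial. Let $\mathcal M$ be its connected component containing the $\Lambda$-point $f(t^p)$. It is smooth over $\Lambda$, hence integral. Since it has a section, $\mathcal M_\C$ is irreducible; in particular, its points are $\beta$-curves.

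The sequence \eqref{seq} gives coboundary maps
$$\partial:H^0(\Omega\otimes g^*N)\longrightarrow H^1(\Omega\otimes g^*Q),$$
whose targets form a vector bundle of rank $c$ on $\mathcal M$. By Proposition \ref{torsor}, its section $\partial(\omega(dg))$ vanishes at the points of $\mathcal M_\C$ where $g^*P$ is trivial. These points form an open set containing $f(t^p)$. Hence this section vanishes identically on $\mathcal M$.

Let $\kappa$ be a variable, and let $\mathcal H\subset\mathcal M\times_\Lambda\Spec\Lambda[\kappa]$ be defined by the conditions
$$g(\zeta+\tau)\equiv j_\zeta(\kappa\tau)\bmod\tau^{\ell+1},\qquad\zeta\in\Sigma.$$
Since $t^p-\zeta=(t-\zeta)^p$ over $\Bbbk$, the curve $g_0$ is a point of $\mathcal H$, with $\kappa=0$. We shrink $\mathcal H$ around this point.

The bundles $f^*TX$, $f^*N$ and $f^*(A/D)$ are ample, and $p$ is large. So $\mathcal H$ is smooth over $\Lambda[\kappa]$, the spaces $H^0(\Omega\otimes g^*N(-\ell\Sigma))$ form a vector bundle $\cV$ on $\mathcal H$, and $\partial$ is surjective on $\cV$. Let $\cV'\subset\cV$ be its kernel, a subbundle of corank $c$. Because the jets are horizontal,
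$$\sigma(g)=\omega(dg)$$
is a section of $\cV$, and therefore of $\cV'$. Its zeros are the horizontal curves in $\mathcal H$.

\smallskip\noindent\emph{Step 2: an approximate solution.}
Over $\Bbbk[\e,\eta]/(\e^{2m+1},\eta^2)$, put
$$g_\nu(t)=\Gamma_\nu(t^p,t).$$
This map extends from $\mathbb G_m$ to $\P^1$. Indeed, let $y$ be one of finitely many coordinates on an affine neighborhood of $f(0)$. Then $\Gamma_\nu^*y$ is a Laurent polynomial in $t$, with poles of order bounded independently of $p$. By Proposition \ref{loops}(iv), the coefficients of the negative powers of $t$ vanish at $s=0$. So the substitution $s=t^p$ gives a function which is regular at $t=0$. The same argument applies at $\infty$.

By (ii), $g_\nu$ is a point of $\mathcal H$ with $\kappa=0$. By (i), the $g_\nu$ define tangent vectors $v_\nu$ at a common point $g_\e$ of $\mathcal H$, which has values in $\Bbbk[\e]/(\e^{2m+1})$ and reduces to $g_0$. If $h=c$, we simply take $g_\e=g_0$.

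Since $d(t^p)=0$, the derivative of $g_\nu$ only involves the second argument of $\Gamma_\nu$. Thus (iii) gives
\begin{equation}\label{columns}
\sigma(g_\e)=0,\qquad d\sigma(v_\nu)=\e^{m_\nu}w_\nu,\qquad w_\nu\equiv\rho(t)\,n_\nu(t^p)\frac{dt}t\bmod\e,
\end{equation}
for some $w_\nu\in g_\e^*\cV'$.

\smallskip\noindent\emph{Step 3: the linearized equations.}
We claim that the image of $d\sigma$ at $g_\e$ contains $\e^mg_\e^*\cV'$.

Since $dg_0=0$, the derivative of $\sigma$ at $g_0$ is the composition
$$H^0(g_0^*TX(-(\ell+1)\Sigma))\stackrel{\omega}{\longrightarrow}H^0(g_0^*N(-(\ell+1)\Sigma))\stackrel{\nabla}{\longrightarrow}H^0(\Omega\otimes g_0^*N(-\ell\Sigma)),$$
where $\nabla$ is the canonical connection of a Frobenius pull-back. The first map is surjective, because $f^*D$ is ample and $p$ is large.

Put $\delta=\deg f^*N$. The source and the target of $\nabla$ have dimensions $p\delta+q-q(\ell+1)k$ and $p\delta-q-q\ell k$. Its kernel consists of the sections $u(t^p)$ with $u\in H^0(f^*N(-\Sigma))$, so it has dimension $\delta+q-qk$. Therefore the image of $\nabla$ has codimension $\delta-q=h$ in the fibre of $\cV$, and codimension $h-c$ in the fibre of $\cV'$.

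The Cartier operator sends $u(t^p)\,t^i\,dt/t$ to $u(s)\,ds/s$ if $i=0$, and to zero if $0<i<p$. It kills the image of $\nabla$. As $\rho(0)=1$ and $\deg\rho<p$, it sends the reduction of $w_\nu$ to $n_\nu\,ds/s$. These $h-c$ elements are linearly independent. So the image of $\nabla$ and the reductions of the $w_\nu$ span the fibre of $\cV'$ at $g_0$. By Nakayama's lemma, the image of $d\sigma$ and the $w_\nu$ generate $g_\e^*\cV'$. The claim now follows from \eqref{columns}.

\smallskip\noindent\emph{Step 4: an exact solution.}
By smoothness, lift $g_\e$ to a $\Bbbk[[\e]]$-point of $\mathcal H$. In formal coordinates $x$ centred at this point, and in a frame of $\cV'$, write
$$\sigma(x)=\sigma(0)+Jx+O(x^2).$$
Here $\sigma(0)$ is divisible by $\e^{2m+1}$. By Step 3, there is a matrix $J'$ over $\Bbbk[[\e]]$ with $JJ'=\e^m\,\mathrm{Id}$. The substitution $x=\e^mJ'y$ turns $\sigma(x)=0$ into
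$$y+O(y^2)=-\e^{-2m}\sigma(0),$$
which has a solution $y$ divisible by $\e$. At the resulting zero of $\sigma$, the Jacobian is congruent to $J$ modulo $\e^{m+1}$. So it is surjective over $\Bbbk((\e))$.

Thus the zero scheme of $\sigma$ has a nonempty open subset which is smooth over $\Spec\Lambda[\kappa]$. Smooth morphisms are open, so this subset dominates $\Spec\Lambda[\kappa]$. It therefore has a complex point, over the given embedding $\Lambda\subset\C$, with $\kappa\ne0$. This point is a horizontal $\beta$-curve $g$. The reparametrized curve $t\mapsto g(t/\kappa)$ has the jet $j_\zeta$ at $t=\kappa\zeta$, for every $\zeta\in\Sigma$.
\end{proof}

\section{Distributions on Fano manifolds}\label{sec:app}

Let $Y$ be a Fano manifold of dimension $n\ge3$, let $H$ be an ample divisor, and put $\beta=H^{n-1}$.

\begin{Lemma}\label{fano}
The complement $X$ of a closed subset of codimension at least two in $Y$ satisfies \eqref{star}.
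\end{Lemma}
\begin{proof}
The manifold $Y$ is simply connected, hence so is $X$. Every $x\in X$ lies on a very free curve in $Y$ \cite[IV.3.9, V.2.13]{K1}, of class $\gamma$, say. If the Picard number is one, this is a $\beta$-curve.

In general, every rational ray in the interior of the cone of nef curves of $Y$ contains the class of a very free rational curve \cite[Theorem 5.7]{JLR}. Apply this to $m\beta-\gamma$ with $m$ large, glue the resulting curve to a suitable cover of the first one, and smooth the union keeping $x$ fixed. In both cases, a general deformation through $x$ lies in $X$.
\end{proof}

\subsection{Vanishing of the obstruction}

\begin{Prop}\label{vanishing}
Let $X\subset Y$ be open, with complement of codimension at least three. Let $D\subset TX$ be a positive, bracket generating subbundle, with quotient $N$. If
$$H^1(X,N^\vee)=H^2(X,\textstyle\bigwedge^2N^\vee)=0,$$
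then $\beta$ is unobstructed, and the interpolation property holds on $X$.
\end{Prop}
\begin{proof}
Let $V$ be a vector bundle on $X$ with a partial connection. As in Bott's vanishing theorem \cite{Bo}, its Atiyah class comes from $H^1(N^\vee\otimes\operatorname{End}V)$. Hence the class $\operatorname{ch}_i(V)\in H^i(X,\Omega_X^i)$ comes from $H^i(\bigwedge^iN^\vee)$, and it vanishes for $i=1,2$. In particular, $\deg V=0$.

The connection induces a linear map $D\otimes V^+\to V/V^+$, which is zero by positivity. So $V^+$ also has a partial connection, and thus has degree zero. Therefore $V^+=0$, and $V$ is $\mu$-semistable.

A general complete intersection surface lies in $X$. So the reflexive extension of $V$ to $Y$ is $\mu$-semistable, with $\operatorname{ch}_1\cdot H^{n-1}=\operatorname{ch}_2\cdot H^{n-2}=0$. By \cite[Theorems 1 and 2]{Si}, such a sheaf is an iterated extension of unitary flat bundles. Since $Y$ is simply connected and $H^1(\O_Y)=0$, it is trivial. The partial connection is then trivial too, because $H^0(X,D^\vee)=0$.

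Now let $P$ be a principal $G$-bundle with a partial connection, and embed $G$ in some $GL_r$. A parallel frame of the associated vector bundle defines a map $X\to GL_r/G$ whose derivative vanishes on $D$. This map is constant, since $D$ is bracket generating. So $P$ has a section carrying $D$ to $D_P$. This section lifts $\beta$, and it pulls $I_P^\bullet$ back to the analogous complex $I_X^\bullet$. The value of a class of $\mathbb H^2(I^\bullet_X)$ on a curve depends only on its image in $H^1(X,N^\vee)$, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(i)]
Let $X=Y\setminus\sing(\sF)$. By the codimension hypothesis and Kodaira vanishing, $H^1(X,N^\vee)=0$, while $\bigwedge^2N^\vee=0$. It remains to show that $D$ is bracket generating on $X$.

The locus where it is not is closed and invariant under $D$. So each of its components is either $X$ or an invariant hypersurface $S$. In the first case $D$ is integrable, and $N$ has Bott's partial connection. In the second case $\O_X(-S)$ has a partial connection. But $H^1(X,N^\vee)=0$ forces every line bundle with a partial connection to have degree zero, and neither of these does.
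\end{proof}

\subsection{Positivity of the tangent sheaf}
The next argument is modelled on the stability proof in \cite[Section 6]{CCJ}.

\begin{Lemma}\label{koszul}
Assume that $Y$ has Picard number one. Let $\sF$ be a distribution whose normal sheaf agrees, on the regular locus $X$, with a sum of ample line bundles. Then every torsion free quotient of $T_\sF$ of rank $r$, with $1\le r\le\codim\sing(\sF)-2$ and $r<n$, has positive degree.
\end{Lemma}
\begin{proof}
Otherwise, the determinant $L$ of the quotient is trivial or anti-ample, and $\bigwedge^rD^\vee\otimes L$ has a nonzero section on $X$. On $X$ we have the exact Koszul complex
$$0\to S^rN^\vee\to\cdots\to\Omega_X^{r-1}\otimes N^\vee\to\Omega_X^r\to\textstyle\bigwedge^rD^\vee\to0.$$
For $0\le i\le r$, the group $H^i(X,\Omega_X^{r-i}\otimes S^iN^\vee\otimes L)$ equals the corresponding group on $Y$, by the codimension hypothesis. It vanishes by the Akizuki--Nakano theorem, or, if $i=0$ and $L$ is trivial, because $H^0(\Omega^r_Y)=0$. So there is no such section.
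\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Here $\det N_\sF=\O(d+2)$, and $T_\sF$ has rank $n-1$ and degree $n-1-d$. Its quotients of rank $r\le d$ have positive degree by Lemma \ref{koszul}. By Bott's formula, a subsheaf of $T\P^n$ of rank $e<n$ has degree at most $e$. Hence a quotient of $T_\sF$ of rank $r>d$ has degree at least
$$(n-1-d)-(n-1-r)=r-d>0.$$
So $T_\sF$ is positive, and Theorem \ref{C}(i) applies.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{C}]
In case (ii), $\det N_\sF$ is ample, since it has positive degree on a general very free curve. Quotients of $T_\sF$ of rank at most $n-2$ have positive degree by Lemma \ref{koszul}, and $T_\sF$ itself has positive degree by hypothesis. So (i) applies.

For the Pfaff system, put $e=n-q$, and note that $q\le e$. At any point, the value and the exterior derivative of a section of $\Omega^1_{\P^n}(a_i)$ can be prescribed arbitrarily, because $a_i\ge2$. By a dimension count, general $\omega_i$ are independent outside a subset of codimension $e+1$, and the $2$-forms $d\omega_i|_D$ are independent outside a further subset of codimension $\binom e2-q+1$. Both numbers are at least four.

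On the remaining open set $X$, the bundle $D$ is bracket generating, and $N=\bigoplus\O(a_i)$ satisfies the vanishing conditions of Proposition \ref{vanishing}. Finally, $D$ is positive by Lemma \ref{koszul}, since $\deg D=n+1-\sum a_i>0$.
\end{proof}

\subsection{An obstructed distribution}
We finish by showing that condition (ii) of Theorem \ref{B} can fail, and that the codimension hypothesis in Theorem \ref{C}(i) is needed even for bracket generating distributions.

\begin{Ex}\label{example}
Let $n\ge7$, and let $\alpha_1,\alpha_2$ be general $1$-forms on $\C^{n+1}$ with linear coefficients. Let $q_1,q_2$ be their contractions with the radial vector field. The form
$$\omega=q_1\alpha_2-q_2\alpha_1$$
defines a distribution $\sF$ of degree $2$ on $\P^n$. Its singular set is the union of $\{q_1=q_2=0\}$ and the finite set where $\alpha_1\wedge\alpha_2=0$. On the regular locus $X$, the Euler sequence identifies $D$ with the kernel of
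$$(\alpha_1,\alpha_2):\O(1)^{\oplus(n+1)}\longrightarrow\O(2)^{\oplus2}.$$

This kernel has degree $n-3>0$, and the map is surjective outside a finite set. The proof of Lemma \ref{koszul}, with $\O(-1)^{\oplus(n+1)}$ in place of $\Omega^1$, shows that $D$ is positive. On the kernel, $d\omega$ agrees with $q_1d\alpha_2-q_2d\alpha_1$. This skew form has rank at least $n-1\ge6$, so it is nonzero on every subspace of codimension two. Hence $D$ is bracket generating on $X$.

On the other hand, $\O(1)^{\oplus(n+1)}$ is the Atiyah bundle of $\O(1)$. So $\O(1)$ has a partial connection along $D$, and the class of a line is obstructed. Every algebraic curve tangent to $\sF$ meets $\sing(\sF)$.
\end{Ex}

\end{document}
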